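\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bU}{\mathbf U}
\newcommand{\bK}{\mathbf K}
\newcommand{\br}{\bar\rho}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\nr}{\mathrm N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
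\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}

\title[Upper bounds for Mordell--Weil ranks]{Upper bounds for Mordell--Weil ranks attached to Hilbert cusp forms and the rank of $J_0(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Galois cohomology of the mod $2$ representations attached to Hilbert cusp forms on $\PGL(2)$, uniformly in the weight and in the degree of the Hecke field. It follows, with no unproved hypothesis, that the Mordell--Weil rank of $J_0(N)$ over $\Q$ is at most $(1+o(1))\dim J_0(N)\log_2N$ for square free $N$, and at most $N^{1+o(1)}$ for all $N$. Similar bounds hold for each simple factor, and for Jacobians of Shimura curves over any totally real field.
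\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a fixed totally real field with ring of integers $\fo$ and adele ring $\A$. Given an ideal $\fn\subset\fo$ and a family $l=(l_v)_{v|\infty}$ of positive even integers, we write $\Pi(l,\fn)$ for the set of cuspidal representations of $\PGL(2,\A)$ which are discrete series of weight $l$ at infinity and have conductor dividing $\fn$. For $\pi\in\Pi(l,\fn)$ and a finite place $v\nmid\fn$, let $a_v(\pi)$ be $q_v^{1/2}$ times the trace of the Satake parameter. These numbers generate a number field $\Q(\pi)$, the Hecke field of $\pi$.

Following Serre \cite{Serre} and Royer \cite{Royer}, Sugiyama and Tsuzuki \cite{ST} found $\pi$ with large Hecke field and non-zero central $L$-values or, under a positivity hypothesis, non-zero central derivatives. The arithmetic motivation comes from weight two. There a central zero of order at most one determines the Mordell--Weil rank of the abelian variety attached to $\pi$ (\cite{GZ}, \cite{KL}, \cite{Zhang}). For zeros of higher order no such theorem is known, and ordinary descent gives a bound which is at least exponential in the dimension $[\Q(\pi):\Q]$. In this paper we prove a bound which is linear in the dimension, whatever the order of vanishing.

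\subsection{}
Let $S$ be the set of places dividing $2\fn\infty$, and $G_S$ the Galois group of the maximal extension of $F$ unramified outside $S$. To $\pi\in\Pi(l,\fn)$ and an embedding $\iota:\Q(\pi)\to\bar\Q_2$ is attached a representation $\rho_{\pi,\iota}:G_S\to\GL(2,\bar\Q_2)$ such that
$$
\tr\rho_{\pi,\iota}(\Frob_v)=\iota(a_v(\pi)),\qquad \det\rho_{\pi,\iota}(\Frob_v)=q_v\qquad(v\notin S)
$$
(\cite{Carayol1}, \cite{Taylor}). Its semisimplified reduction $\br_{\pi,\iota}$ takes values in $\SL(2,\bar\F_2)$. We abbreviate $\dim H^i$ to $h^i$. With $\omega(\cdot)$ the number of prime divisors, set
$$
\fn_2=\prod_{v\nmid 2,\ \ord_v(\fn)\ge2}\fp_v^{\ord_v(\fn)},\qquad
X(\fn)=\omega(\fn)+2^{\omega(\fn_2)}\{\log(2\nr(\fn_2))\}^2 .
$$
Thus $X(\fn)\ll\omega(\fn)+1=o(\log\nr(\fn))$ for square free $\fn$, and $X(\fn)\ll_\epsilon\nr(\fn)^\epsilon$ for all $\fn$.

\begin{thm}\label{T1}
There is a constant $C>1$, depending only on $F$, with the following properties.
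\begin{itemize}
\item[(1)] For all $l$, $\fn$ and $\pi\in\Pi(l,\fn)$,
$$
\frac1{[\Q(\pi):\Q]}\sum_{\iota}h^1(G_S,\br_{\pi,\iota})\le\log_2\nr(\fn)+C\,X(\fn).
$$
\item[(2)] If $\fn_2=\fo$, for instance if $\fn$ is square free, then
$$
\sum_{\br}2^{\,h^1(G_S,\br)}\le C^{\,\omega(\fn)+1}\,\nr(\fn),
$$
where $\br$ runs over the isomorphism classes of all the $\br_{\pi,\iota}$ with $\pi\in\bigcup_l\Pi(l,\fn)$.
\end{itemize}
\end{thm}

Since $h^1(G_S,\rho_{\pi,\iota})\le h^1(G_S,\br_{\pi,\iota})$, this also bounds the $2$-adic Bloch--Kato Selmer groups at the center of symmetry, independently of the weight.

The main ingredient is that large Galois cohomology forces many congruences. Let $\tilde F$ be the field generated over $F$ by all the $2^n$-th roots of all the units of $\fo$, for all $n$. It contains $\mu_{2^\infty}$, and is a pro-$2$ Galois extension of $F$ unramified outside $2\infty$. Let $\tilde G\subset G_S$ be the subgroup fixing it. We call $\br=\br_{\pi,\iota}$ \emph{generic} if $\br|_{\tilde G}$ is irreducible, and \emph{exceptional} otherwise. Put $\bU=\bK_0(\fn)\cap\bK(4)$ and
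$$
m(\br)=\sum_{\pi'}\dim(\pi'_\fin)^{\bU}.
$$
Here $\pi'$ runs over the cuspidal representations of $\GL(2,\A)$ of parallel weight two whose residual representation is $\br$, for an isomorphism $\C\cong\bar\Q_2$ extending $\iota$.

\begin{thm}\label{T2}
If $\br=\br_{\pi,\iota}$ is generic, then $m(\br)\geq1$, and both $h^1(G_S,\br)$ and $h^1(G_S,\ad\br)$ are at most
$$\log_2m(\br)+O(\omega(\fn)+1).$$
The implied constant depends only on $F$.
\end{thm}

\subsection{}
Let $J_0(N)$ be the Jacobian of the modular curve $X_0(N)$ over $\Q$. For prime $N$, the rank of $J_0(N)(\Q)$ is conjectured to be asymptotic to $\frac12\dim J_0(N)$. Brumer \cite{Brumer} bounded the analytic rank by a constant multiple of the dimension under the generalized Riemann hypothesis, and Kowalski and Michel \cite{KM} removed this hypothesis. Together with the Gross--Zagier formula, the work \cite{KMV} gives the following.

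\begin{thm}[Kowalski, Michel and VanderKam]\label{T3}
As $N\to\infty$ through primes,
\begin{align*}
\rank J_0(N)(\Q)&\ge(\tfrac7{16}-o(1))\dim J_0(N),\\
\ord_{s=1}L(J_0(N),s)&\le(\tfrac65+o(1))\dim J_0(N).
\end{align*}
\end{thm}

The second inequality bounds the Mordell--Weil rank only through the Birch and Swinnerton-Dyer conjecture. Unconditionally, Ooe and Top \cite{OT} bound the rank of an abelian variety linearly in the logarithm of its conductor. Their constants involve the degree of the field of $2$-torsion points, and grow at least exponentially with the dimension. To our knowledge, no bound for $\rank J_0(N)(\Q)$ which is polynomial in $N$ has been published. Theorem~\ref{T1} yields one.

\begin{thm}\label{T4}
For every $N\geq1$,
$$
\rank J_0(N)(\Q)\le\dim J_0(N)\,\{\log_2N+O(X(N))\}
$$
with an absolute implied constant. In particular,
\begin{itemize}
\item[(i)] $\rank J_0(N)(\Q)\le\dim J_0(N)\,\{\log_2N+O(1)\}$ for prime $N$,
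\item[(ii)] $\rank J_0(N)(\Q)\le(1+o(1))\dim J_0(N)\log_2N$ for square free $N$,
\item[(iii)] $\rank J_0(N)(\Q)\ll_\epsilon N^{1+\epsilon}$ for all $N$.
\end{itemize}
\end{thm}

By Theorems~\ref{T3} and \ref{T4}, large primes $N$ satisfy
$$N\ll\rank J_0(N)(\Q)\ll N\log N.$$
We do not know how to remove the factor $\log N$, which conjecturally should not be there.

More generally, call an abelian variety $A$ over $F$ \emph{modular of level $\fn$} if $V_2(A)\otimes\bar\Q_2$ is a direct sum of representations of the form $\bigoplus_\iota\rho_{\pi,\iota}$, with $\pi\in\Pi((2,\dots,2),\fn)$ and repetitions allowed. The quotients of $J_0(N)$ over $\Q$ are examples. So are the Jacobians of the Shimura curves over $F$ attached, modulo the center, to Eichler orders of reduced discriminant $\fn$ (\cite{Carayol1}, \cite{Zhang}).

\begin{thm}\label{T5}
Let $A/F$ be modular of level $\fn$. Let $\eta$ be an idele class character of $F$ with $\eta^2=1$ and conductor $\ff_\eta$, and let $A^\eta$ be the twist of $A$ by $\eta$. Then, with $C$ as in Theorem~\ref{T1},
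\begin{align*}
\rank A^\eta(F)&\le\dim_{\F_2}\Sel_2(A^\eta/F)\\
&\le\dim A\,\{\log_2\nr(\fn)+C\,X(\fn)+2\,\omega(\ff_\eta)\}.
\end{align*}
\end{thm}

\begin{cor}\label{C6}
Let $A/\Q$ be a semistable abelian variety of conductor $N_A$ such that $\End_\Q(A)\otimes\Q$ is a totally real field of degree $\dim A$. Then $\rank A(\Q)\ll\log N_A$ with an absolute implied constant.
\end{cor}

For elliptic curves, a bound of this shape follows from classical $2$-descent (\cite{BK}); the point here is the independence of the dimension. For comparison, Mestre's method \cite{Mestre}, which assumes both the Riemann hypothesis for $L(A,s)$ and the Birch and Swinnerton-Dyer conjecture, saves only a further factor $\log\log N$, where $N$ is the level.

\subsection{}
The argument runs as follows. In characteristic $2$, a Frobenius twist of $\br$ is a subquotient of $\ad\br$, so rational points give infinitesimal deformations of $\br$. This observation is due to Dummigan \cite{Dummigan}, who used it to explain Watkins' conjecture on modular degrees \cite{Watkins} by a conjectural $2$-adic isomorphism between a deformation ring and a Hecke algebra. We compare the tangent space with the rank of the Hecke algebra instead. An Artinian complete intersection of embedding dimension $s$ has length at least $2^s$, which makes Theorem~\ref{T2} plausible.

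Our proof uses no modularity lifting theorem, but it borrows the auxiliary levels and the limiting process of Taylor and Wiles \cite{TW}. When $\br$ is dihedral, the usual auxiliary places do not detect the relevant classes; see \cite{Allen} for this difficulty. We therefore use places at which Frobenius is unipotent and non-trivial. They are chosen in \S2. At such places newforms appear, and we have no control over their number. In \S3 we discard them by means of a factorization $d-1=bx$, where $d$ is a diamond operator, $b$ cuts out the unramified locus, and $x$ kills the Steinberg forms. With $s$ auxiliary places, this leaves a space of dimension $O(2^sm(\br))$. In \S4 we show that each $b$ vanishes to order four in a suitable sense, which bounds the same dimension from below by about $4^s$ and proves Theorem~\ref{T2}. In \S5 we treat the exceptional representations by class numbers and deduce the remaining results. The commutative algebra is collected in \S6.

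\medskip
\noindent{\bf Notation} :
\begin{itemize}
\item Implied constants depend only on $F$, unless indicated.
\item For a finite place $v$: $\fp_v$ is the prime ideal, $q_v$ its norm, $\varpi_v$ a prime element, $G_v\supset I_v$ decomposition and inertia groups, and $\Frob_v$ an arithmetic Frobenius element.
\item $\bK_0(\fn)$, $\bK(4)$ : the subgroups of $\GL(2,\hat\fo)$ of matrices which are upper triangular modulo $\fn$, respectively trivial modulo $4$.
\item $\cO$ : the integer ring of a sufficiently large finite extension of $\Q_2$, with prime element $\varpi$ and residue field $\F$.
\item $\ad\br$ : the space of all $2\times2$ matrices, with $G_S$ acting by conjugation through $\br$. Its subspace of trace zero is $\ad^0\br$.
\item Irreducible means absolutely irreducible.
\end{itemize}

\section{Choice of auxiliary places : the Galois side}

Let $\br=\br_{\pi,\iota}:G_S\to\SL(2,\F)$. We have $\#S\ll\omega(\fn)+1$. Class field theory and the local Euler characteristic formula (\cite[Chapters VII and VIII]{NSW}) give
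\begin{equation}\label{std}
h^1(G_S,\F)+h^2(G_S,\F)\ll\#S,\qquad\sum_{v\in S}h^1(G_v,V)\ll\#S\cdot\dim V
\end{equation}
for any finite $\F[G_S]$-module $V$.

By Dickson's classification (see \cite[I, \S6]{KW}), a finite irreducible subgroup of $\SL(2,\bar\F_2)$ is either dihedral of order $2m$ with $m\geq3$ odd, or conjugate to the simple group $\SL(2,\F_{2^a})$ with $a\ge2$. In particular it has even order and is generated by three elements. By Kummer theory, $\Gal(\tilde F/F)$ is topologically finitely generated. Hence $\tilde F$ contains only finitely many quadratic extensions of $F$.

\begin{lem}\label{exc}
If $\br$ is exceptional, there are a field $K$ with $F\subset K\subset\tilde F$, $[K:F]\le2$, and a character $\psi:\Gal(\bar F/K)\to\bar\F_2^\times$ such that the restriction of $\br$ to $K$ is $\psi\oplus\psi^{-1}$. If $K\ne F$, then $\br$ is induced from $\psi$, and the conjugate of $\psi$ over $F$ is $\psi^{-1}$.
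\end{lem}
\begin{proof}
If $\br$ is reducible, take $K=F$. Otherwise $\br(\tilde G)$ is a proper normal subgroup of $\br(G_S)$ of $2$-power index. So $\br(G_S)$ is dihedral, and $\br(\tilde G)$ is its cyclic subgroup of index two.
\end{proof}

\subsection{}
The scalar matrices have trace zero. Put $W=\ad^0\br/\F$.

\begin{lem}\label{square}
There is a $G_S$-equivariant bijection $\br\to W$ which is semilinear for the Frobenius of $\F$. Moreover,
$$h^1(G_S,\br)\le h^1(G_S,\ad\br)+O(\#S).$$
\end{lem}
\begin{proof}
The map
$$
\begin{bmatrix}x\\y\end{bmatrix}\mapsto\begin{bmatrix}x\\y\end{bmatrix}\begin{bmatrix}y&x\end{bmatrix}=\begin{bmatrix}xy&x^2\\y^2&xy\end{bmatrix}
$$
is $\SL(2,\F)$-equivariant, and modulo scalars it is additive and bijective. Hence
\begin{align*}
h^1(G_S,\br)=h^1(G_S,W)&\le h^1(G_S,\ad^0\br)+h^2(G_S,\F)\\
&\le h^1(G_S,\ad\br)+1+h^2(G_S,\F).
\end{align*}
Now use \eqref{std}.
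\end{proof}

\subsection{}
From here to the end of \S4, we suppose that $\br$ is generic. Let $\Sigma$ be the set of $\sigma\in\tilde G$ such that $\br(\sigma)$ has order two. It is not empty, since $\br(\tilde G)$ is irreducible. For $\sigma\in\Sigma$, the matrix $e_\sigma=\br(\sigma)-1$ is non-zero with square zero. For a cocycle $c:G_S\to\ad\br$, set
$$\ell_\sigma(c)=\tr(e_\sigma\,c(\sigma)).$$
This vanishes on coboundaries, because $e_\sigma$ commutes with $\br(\sigma)$.

\begin{lem}\label{detect}
The common kernel of the forms $\ell_\sigma$ $(\sigma\in\Sigma)$ on $H^1(G_S,\ad\br)$ has dimension $O(\#S)$.
\end{lem}
\begin{proof}
The trace of a cocycle is a homomorphism $G_S\to\F$. By \eqref{std}, it suffices to bound the common kernel on $H^1(G_S,\ad^0\br)$. Let $c$ represent a class in it, and let $\bar c$ be its image with values in $W$.

Fix $\sigma\in\Sigma$. The form $\lambda(Y)=\tr(e_\sigma Y)$ is well defined on $W$ since $\tr e_\sigma=0$. It is non-zero on $W$ since $e_\sigma$ is not scalar. Let $G'=\tilde G\cap\ker\br$, a normal subgroup of $G_S$. For $\gamma\in G'$ we have $\gamma\sigma\in\Sigma$, $e_{\gamma\sigma}=e_\sigma$ and $c(\gamma\sigma)=c(\gamma)+c(\sigma)$. Therefore $\lambda(\bar c(\gamma))=0$. The $\F$-span of $\bar c(G')$ is a $G_S$-submodule of $W$, and $W$ is irreducible by Lemma~\ref{square}. Thus $\bar c(G')=0$, and $\bar c$ is inflated from $G_S/G'$.

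This group is an extension of $\Gal(\tilde F/F)$ by $\br(\tilde G)$, so it has $O(1)$ topological generators. Hence $h^1(G_S/G',W)\ll1$. Finally, the kernel of $H^1(G_S,\ad^0\br)\to H^1(G_S,W)$ has dimension at most $h^1(G_S,\F)\ll\#S$.
\end{proof}

\begin{prop}\label{places}
There are integers $s,\kappa\ge0$ with
$$s+\kappa=h^1(G_S,\ad\br),\qquad\kappa\ll\#S,$$
such that for every $n\ge1$ one can find a set $Q=\{v_1,\dots,v_s\}$ of $s$ places outside $S$, and Frobenius elements $\phi_i\in G_{v_i}$, with the following properties.
\begin{itemize}
\item[(a)] $q_{v_i}\equiv1\pmod{2^n}$, and all units of $\fo$ are $2^n$-th powers modulo $\fp_{v_i}$.
\item[(b)] $e_i=\br(\phi_i)-1$ is non-zero with square zero.
\item[(c)] The forms $\ell_i(c)=\tr(e_i\,c(\phi_i))$ on $H^1(G_S,\ad\br)$ are linearly independent.
\item[(d)] Every cocycle $c':G_{S\cup Q}\to\ad\br$ takes scalar values on each $I_{v_i}$.
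\end{itemize}
\end{prop}
\begin{proof}
Let $E\subset H^1(G_S,\ad\br)$ consist of the classes which have trace zero and are trivial on $G_v$ for all $v\in S$, the infinite places included. It has codimension $O(\#S)$ by \eqref{std}. Choose $\sigma_1,\dots,\sigma_s\in\Sigma$ such that the $\ell_{\sigma_i}|_E$ form a basis of the span of all the $\ell_\sigma|_E$. By Lemma~\ref{detect}, $\kappa=h^1(G_S,\ad\br)-s$ is $O(\#S)$.

Take a finite quotient of $G_S$ through which factor $\br$, all the cocycles $G_S\to\ad\br$ (which are finite in number), and the action on the $2^n$-th roots of the units. By the Chebotarev density theorem, there are distinct places $v_i\notin S$ and Frobenius elements $\phi_i$ with the same image as $\sigma_i$ in this quotient. Then (a), (b) and (c) hold, and the $\ell_i$ are independent even on $E$.

To prove (d), let $\tau_i\in I_{v_i}$ generate the tame inertia group topologically. The restriction of $c'$ to $I_{v_i}$ is a homomorphism to a $2$-group, so it is determined by $c'(\tau_i)$. In the tame quotient we have $\phi_i\tau_i\phi_i^{-1}=\tau_i^{q_{v_i}}$ with $q_{v_i}$ odd. Hence $c'(\tau_i)$ commutes with $e_i$, that is,
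$$c'(\tau_i)=y_i+y_i'\,e_i\qquad(y_i,y_i'\in\F).$$
For $c\in E$, consider the class $\tr(c\cup c')$ in $H^2(F,\F)=\mathrm{Br}(F)[2]\otimes_{\F_2}\F$. The sum of its local invariants is zero. The invariants at $S$ vanish by the definition of $E$. Those outside $S\cup Q$ vanish because both classes are unramified there. At $v_i$ the class $c$ is unramified, so the invariant is
$$\tr(c(\phi_i)\,c'(\tau_i))=y_i\tr c(\phi_i)+y_i'\,\ell_i(c)=y_i'\,\ell_i(c).$$
Thus $\sum_iy_i'\ell_i=0$ on $E$, and all the $y_i'$ are zero.
\end{proof}

\section{Hecke modules at auxiliary levels : the automorphic side}

Let $j\in\{0,1\}$ have the parity of $[F:\Q]$. Let $B$ be the quaternion algebra over $F$ which splits at all finite places and at exactly $j$ infinite places. For an open subgroup $\bU'\subset\bK(4)$, set
$$Y(\bU')=B^\times\backslash\{(\C-\R)^j\times\GL(2,\A_\fin)/\bU'\}.$$
This is a finite set if $j=0$ and a Riemann surface if $j=1$.

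Suppose that $\gamma\in B^\times$ fixes a point of the space in braces. Its two eigenvalues are algebraic units congruent to $1$ modulo $4$, and they have the same absolute value at every infinite place. Their ratio is then a root of unity congruent to $1$ modulo $4$, hence equal to $1$. As $\gamma$ is semisimple, we conclude that
\begin{equation}\label{neat}
\text{all stabilizers in $B^\times$ are contained in $\fo^\times$.}
\end{equation}
In particular $Y(\bU)$ is an unramified covering of the fixed space $Y(\bK(4))$, which has the homotopy type of a finite complex. The degree is at most $[\GL(2,\hat\fo):\bK_0(\fn)]$. Therefore
\begin{equation}\label{betti}
\dim H^j(Y(\bU),\F)\ll2^{\omega(\fn)}\,\nr(\fn).
\end{equation}

\subsection{}
Fix $n\geq1$ and $Q$ as in Proposition~\ref{places}. Let $\Delta_i$ be the quotient of $(\fo/\fp_{v_i})^\times$ of order $2^n$, and $\Delta=\prod_i\Delta_i$. Put $\bU_0=\bU\cap\bK_0(\fp_{v_1}\cdots\fp_{v_s})$. The lower right entry defines a surjection $\bU_0\to\Delta$; let $\bU_1$ be its kernel. By \eqref{neat} and Proposition~\ref{places} (a), $\Delta$ acts freely on $Y(\bU_1)$, with quotient $Y(\bU_0)$.

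For $v\notin S\cup Q$, let $T_v$ and $S_v$ be the Hecke operators of $\mathrm{diag}(\varpi_v,1)$ and $\mathrm{diag}(\varpi_v,\varpi_v)$. In the polynomial ring over $\cO$ on these symbols, let $\fm$ be the maximal ideal generated by $\varpi$, the $T_v-\tr\br(\Frob_v)$ and the $S_v-1$.

Let $\bU'$ be one of $\bU$, $\bU_0$, $\bU_1$. When $j=1$, the operator $T_v$ acts on $H^0$ and $H^2$ as $q_v+1$ times a permutation of the connected components, hence as zero modulo $\varpi$. The trace of the irreducible representation $\br$ is not identically zero. So for either value of $j$,
\begin{equation}\label{conc}
H^i(Y(\bU'),\F)_\fm=0\qquad(i\ne j).
\end{equation}
Hence $H^j(Y(\bU'),\cO)_\fm$ is free over $\cO$, with reduction $H^j(Y(\bU'),\F)_\fm$. One-dimensional representations and Eisenstein series do not contribute to it, as $\br$ is irreducible. By the Eichler--Shimura isomorphism and the Jacquet--Langlands correspondence,
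\begin{equation}\label{spec}
H^j(Y(\bU'),\cO)_\fm\otimes_\cO\bar\Q_2\cong\bigoplus_{\pi'}\{(\pi'_\fin)^{\bU'}\}^{\oplus2^j},
\end{equation}
where $\pi'$ is as in the definition of $m(\br)$.

\begin{lem}\label{mult}
We have $2^jm(\br)=\dim H^j(Y(\bU),\F)_\fm>0$. Consequently,
$$\sum_{\br\ \mathrm{generic}}m(\br)\ll2^{\omega(\fn)}\,\nr(\fn).$$
\end{lem}
\begin{proof}
The equality follows from \eqref{spec}, and the last assertion from \eqref{betti}. The representation $\pi$ contributes to $H^j(Y(\bU),\mathcal L)_\fm$, where $\mathcal L$ is the local system of $\cO$-modules defined by $\bigotimes_{v|\infty}(\mathrm{Sym}^{l_v-2}\otimes\det^{1-l_v/2})$, with $\bU$ acting through its components above $2$. Since $\bU\subset\bK(4)$, the local system $\mathcal L/\varpi\mathcal L$ is constant, compatibly with the Hecke operators. Hence $H^j(Y(\bU),\F)_\fm\ne0$.
\end{proof}

Set $M=H^j(Y(\bU_1),\cO)_\fm$ and $\bar M=M/\varpi M$. They are non-zero by \eqref{spec} and Lemma~\ref{mult}.

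\begin{lem}\label{free}
$M$ is a free $\cO[\Delta]$-module.
\end{lem}
\begin{proof}
By \eqref{conc} and the Hochschild--Serre spectral sequence,
$$H^1(\Delta,\bar M)=H^{j+1}(Y(\bU_0),\F)_\fm=0.$$
As $\Delta$ is a $2$-group, $\bar M$ is free over $\F[\Delta]$. A lift of a basis generates $M$ by Nakayama's lemma, and is a basis by comparison of $\cO$-ranks.
\end{proof}

\subsection{}
Let $\T\subset\End_\cO(M)$ be the $\cO$-algebra generated by the $T_v$ and $S_v$. It is reduced and local, with residue field $\F$; we write $\fm_\T$ for its maximal ideal. Since $\br$ is irreducible, Carayol's descent theorem \cite[Th\'eor\`eme 2]{Carayol2} assembles the representations $\rho_{\pi'}$ into a lift
$$
\rho:G_{S\cup Q}\to\GL(2,\T),\qquad\tr\rho(\Frob_v)=T_v,\quad\det\rho(\Frob_v)=q_vS_v,
$$
of $\br$. The group $\rho(I_{v_i})$ is pro-$2$, so $\rho$ is tame at $v_i$. With $\tau_i$ a generator of tame inertia as before, put
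$$\Phi_i=\rho(\phi_i),\qquad d_i=\det\rho(\tau_i).$$
By class field theory, $d_i$ acts on $M$ as a central element of $\GL(2,\fo_{v_i})$ whose residue class generates $(\fo/\fp_{v_i})^\times$. Thus $d_i$ acts as a generator of $\Delta_i$.

Let $\alpha_i$ be the Hecke operator $[\bU_1\,\mathrm{diag}(\varpi_{v_i},1)\,\bU_1]$. Let $\T'=\T[\alpha_1,\dots,\alpha_s]$, a commutative subring of $\End_\cO(M)$, and put $\beta_i=\tr\Phi_i-\alpha_i$.

If $\pi'$ occurs in $M$, the conductor exponent of $\pi'_{v_i}$ is at most one. The restriction of $\rho_{\pi'}$ to any decomposition group at a finite place not above $2$ is described by the local Langlands correspondence (\cite{Carayol1}, \cite{Taylor}). So on the $\pi'$-component of \eqref{spec} we are in one of three cases.
\begin{itemize}
\item[(U)] $\pi'_{v_i}$ is unramified. Its fixed space has dimension two, $\rho(\tau_i)=1$, and $\alpha_i$ satisfies the characteristic polynomial of $\Phi_i$.
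\item[(St)] $\pi'_{v_i}$ is an unramified twist of the Steinberg representation. Then $d_i=1$, the operator $\alpha_i$ is scalar, the eigenvalues of $\Phi_i$ are $\alpha_i$ and $\beta_i=q_{v_i}\alpha_i$, and the image of $\rho(\tau_i)-1$ lies in the $\beta_i$-eigenline.
\item[(P)] $\pi'_{v_i}$ is a ramified principal series. Then $d_i\neq1$, the operator $\alpha_i$ is scalar, and in a suitable basis $\Phi_i=\mathrm{diag}(\beta_i,\alpha_i)$ and $\rho(\tau_i)=\mathrm{diag}(d_i,1)$.
\end{itemize}
The relations
\begin{equation}\label{rel}
\alpha_i\beta_i=\det\Phi_i,\qquad(\Phi_i-\beta_i)(\rho(\tau_i)-1)=0
\end{equation}
hold in each case. Since $M$ is torsion free, they hold over $\T'$. The first one gives $(\alpha_i-1)^2\in\fm_\T\T'$. So $\T'$ is local, its maximal ideal is generated by $\fm_\T$ and the $\alpha_i-1$, and this ideal contains the $\beta_i-1$.

Choose $w_i\in\T^2$ whose reduction is not killed by $e_i$. Then $(\Phi_i-1)w_i$ and $w_i$ form a basis of $\T^2$. Define $b_i\in\fm_\T$ by
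\begin{equation}\label{defb}
\rho(\tau_i)w_i\in b_i\,(\Phi_i-1)w_i+\T\,w_i.
\end{equation}

\begin{lem}\label{factor}
In $\T'$ we have
$$
d_i-1=b_i\,x_i,\qquad\text{where}\quad x_i=\beta_i-(1+d_i+\dots+d_i^{\,q_{v_i}-1})\,\alpha_i.
$$
The entries of $\rho(\tau_i)-1$ generate the ideal $b_i\T'$.
\end{lem}
\begin{proof}
We drop the index $i$ and write $q=q_{v_i}$. The vectors $(\Phi-\alpha)w$ and $w$ form a basis of $\T'^2$. By \eqref{rel} and the Cayley--Hamilton theorem, the matrix of $\Phi$ in this basis is $\left[\begin{smallmatrix}\beta&1\\0&\alpha\end{smallmatrix}\right]$. The kernel of $\Phi-\beta$ is therefore spanned by the first basis vector. By \eqref{rel} it contains the image of $\rho(\tau)-1$. In view of \eqref{defb} and the definition of $d$, the matrix of $\rho(\tau)$ is $\left[\begin{smallmatrix}d&b\\0&1\end{smallmatrix}\right]$. The tame relation $\Phi\,\rho(\tau)=\rho(\tau)^q\,\Phi$ now reads
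$$
\begin{bmatrix}\beta d&\beta b+1\\0&\alpha\end{bmatrix}
=\begin{bmatrix}\beta d^q&d^q+(1+d+\dots+d^{q-1})\,\alpha b\\0&\alpha\end{bmatrix}.
$$
Since $\beta$ is a unit, we get $d^q=d$ and then $d-1=bx$. The last assertion follows, because the ideal generated by the entries does not depend on the basis.
\end{proof}

\subsection{Extraction of the old part}
We have no useful bound for $\dim\bar M/(d_1-1,\dots,d_s-1)\bar M$, which counts all the forms on $\bU_0$ with residual representation $\br$. Dividing by the $b_i$ instead gives a bound independent of $n$.

\begin{prop}\label{old}
We have
\begin{align}
\dim\bar M/(b_1,\dots,b_s)\bar M&\le2^{s+j}\,m(\br),\label{upper}\\
\dim\bar M/(b_1^a,\dots,b_s^a)\bar M&\ge a^s\qquad(a=1,2,4,\dots,2^{n-1}).\label{lower}
\end{align}
\end{prop}
\begin{proof}
Put $t_i=d_i-1$. By Lemma~\ref{free}, $\bar M$ is free over
$$\F[\Delta]=\F[t_1,\dots,t_s]/(t_1^{2^n},\dots,t_s^{2^n}).$$
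For $a$ as in \eqref{lower}, it is therefore free over the subring generated by the $t_i^a$. This subring is a polynomial ring in the $t_i^a$ truncated at the exponent $2^n/a\geq2$. Hence $t_1^a,\dots,t_s^a$ are independent on $\bar M$ in the sense of \S6.1. Since $t_i^a=b_i^ax_i^a$, repeated use of Lemma~\ref{lech} shows that $b_1^a,\dots,b_s^a$ are independent, and then that
$$\dim\bar M/(b_1^a,\dots,b_s^a)\bar M=a^s\dim\bar M/(b_1,\dots,b_s)\bar M.$$
The last dimension is positive by Nakayama's lemma. This proves \eqref{lower}.

Let $M_\Delta=M/(t_1,\dots,t_s)M$, a free $\cO$-module, and let $x=x_1\cdots x_s$. Applying Lemma~\ref{lech} to $t_1,\dots,t_s$ in turn, we see that multiplication by $x$ is an injection
$$\bar M/(b_1,\dots,b_s)\bar M\longrightarrow M_\Delta/\varpi M_\Delta.$$
Its image is the image of $xM_\Delta$, so its dimension is at most the $\cO$-rank of $xM_\Delta$. The space $M_\Delta\otimes\bar\Q_2$ is the sum of the components which are of type (U) or (St) at every $v_i$. On it, $x_i$ acts as $\beta_i-q_{v_i}\alpha_i$, which kills the components of type (St) at $v_i$. The components of type (U) at all the $v_i$ have total dimension $2^{s+j}m(\br)$. This proves \eqref{upper}.
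\end{proof}

\section{An estimation of the multiplicity : the generic case}

We keep the notation of \S3. The dual of $\fm_\T/(\fm_\T^2+\varpi\T)$ is the space of $\cO$-algebra homomorphisms $\theta:\T\to\F[\varepsilon]$, where $\varepsilon^2=0$. Writing
$$\theta\circ\rho=(1+\varepsilon c_\theta)\,\br$$
defines a cocycle $c_\theta:G_{S\cup Q}\to\ad\br$. The linear map $\theta\mapsto[c_\theta]$ is injective, since $\T$ is generated by traces and determinants.

\begin{lem}\label{tangent}
\begin{itemize}
\item[(1)] We have $b_i\in\fm_\T^2+\varpi\T$ for all $i$.
\item[(2)] Let $\mathfrak j\subset\T$ be the ideal generated by $\varpi$, the entries of the $\rho(\tau_i)-1$, and the elements $\det(\Phi_i-1)$. There are $z_1,\dots,z_\kappa$ such that $\fm_\T=\mathfrak j+(z_1,\dots,z_\kappa)$.
\end{itemize}
\end{lem}
\begin{proof}
By Proposition~\ref{places} (d), the matrix $\theta(\rho(\tau_i))$ is scalar for every $\theta$. Hence $\theta(b_i)=0$ by \eqref{defb}, which proves (1).

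Suppose $\theta(\mathfrak j)=0$. Then $c_\theta$ vanishes on the $I_{v_i}$, so it is a cocycle of $G_S$. In characteristic $2$ the matrix $e_i$ is its own adjugate, and $(1+e_i)e_i=e_i$. Therefore
$$
0=\theta(\det(\Phi_i-1))=\det\bigl(e_i+\varepsilon\,c_\theta(\phi_i)(1+e_i)\bigr)=\varepsilon\,\ell_i(c_\theta).
$$
By Proposition~\ref{places} (c), such $\theta$ form a space of dimension at most $h^1(G_S,\ad\br)-s=\kappa$. Now (2) follows from Nakayama's lemma.
\end{proof}

Let $\Lambda=\F[[Y_1,\dots,Y_s,Z_1,\dots,Z_\kappa]]$. Give each $Y_i$ the weight $1$ and each $Z_i$ the weight $2$. Let $\Lambda_{\ge k}$ be the ideal generated by the monomials of weight at least $k$.

\begin{lem}\label{four}
The assignment $Y_i\mapsto\alpha_i-1$, $Z_i\mapsto z_i$ defines a surjection $\Lambda\to\T'/\varpi\T'$, and every $b_i$ lies in the image of $\Lambda_{\ge4}$.
\end{lem}
\begin{proof}
Let $R=\T'/\varpi\T'$, with maximal ideal $\fm_R$. By Lemma~\ref{factor} and Lemma~\ref{tangent} (1), the entries of $\rho(\tau_i)-1$ lie in $b_iR\subset\fm_R^2$. By \eqref{rel},
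$$\det(\Phi_i-1)=(\alpha_i-1)(\beta_i-1)\in\fm_R^2.$$
Thus $\mathfrak jR\subset\fm_R^2$, and
\begin{equation}\label{incl}
\fm_\T R\subset\fm_R^2+(z_1,\dots,z_\kappa).
\end{equation}
Since $\fm_R$ is generated by $\fm_\T$ and the $\alpha_i-1$, Nakayama's lemma shows that it is generated by the $z_i$ and the $\alpha_i-1$. This gives the surjectivity. The right-hand side of \eqref{incl} is the image of $\Lambda_{\ge2}$, and $b_i\in(\fm_\T R)^2$ by Lemma~\ref{tangent} (1). The second assertion follows.
\end{proof}

\subsection{The proof of Theorem~\ref{T2}}
The field $\F$ and the integers $s$, $\kappa$ do not depend on $n$. For every $n$, Lemma~\ref{four} makes $\bar M$ a $\Lambda$-module and provides lifts of the $b_i$ to $\Lambda_{\ge4}$. By Proposition~\ref{old}, the hypotheses of Proposition~\ref{length} below hold with $H=2^{s+j}m(\br)$. Hence
$$2^{s+j}\,m(\br)\ge4^s\,2^{-\kappa},$$
and so
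$$h^1(G_S,\ad\br)=s+\kappa\le\log_2m(\br)+2\kappa+1.$$
As $\kappa\ll\#S$, the theorem follows from Lemmas~\ref{square} and \ref{mult}. \qed

\section{An estimation on average : the exceptional case}

Fix $\pi\in\Pi(l,\fn)$, and let $\bar\Q\subset\C$. In this section $\iota$ runs over the embeddings $\bar\Q\to\bar\Q_2$. They form a principal homogeneous space under $\Gal(\bar\Q/\Q)$, with an invariant probability measure $d\iota$. The average in Theorem~\ref{T1} (1) equals $\int h^1(G_S,\br_{\pi,\iota})\,d\iota$.

Let $K$ be one of the finitely many fields allowed in Lemma~\ref{exc}, and let $\chi:\Gal(\bar F/K)\to\bar\Q^\times$ be a character of finite odd order. We write $\bar\chi_\iota$ for the reduction of $\iota\circ\chi$. For fixed $\iota$, every continuous character with values in $\bar\F_2^\times$ is $\bar\chi_\iota$ for a unique $\chi$, which has the same kernel. Let $\mathcal X(\pi)$ be the set of pairs $(K,\chi)$ such that, for at least one $\iota$, the representation $\br_{\pi,\iota}$ is exceptional and $(K,\bar\chi_\iota)$ is as in Lemma~\ref{exc}. This set is stable under $\chi\mapsto\chi^{-1}$.

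\begin{lem}\label{count}
For $(K,\chi)\in\mathcal X(\pi)$, the conductor of $\chi$ divides $2\fn_2$. Moreover $\#\mathcal X(\pi)\ll2^{\omega(\fn_2)}$.
\end{lem}
\begin{proof}
Fix $K$. Since $\chi$ has odd order, it is unramified at infinity and tame above $2$. So there are $O(1)$ possibilities for its restrictions to the inertia groups above $2$.

Let $v\nmid2$ be a finite place. As $K/F$ is unramified at $v$, the group $I_v$ is also an inertia group of $K$. The Artin conductor at $v$ does not increase under reduction, so the conductor exponent of $\chi$ above $v$ is at most $\ord_v(\fn)$. By local-global compatibility, the eigenvalues of $\rho_{\pi,\iota}(g)$ for $g\in I_v$ are the images under $\iota$ of two roots of unity which depend only on $\pi_v$ and $g$. Their components of odd order are $\chi(g)$ and $\chi(g)^{-1}$. If $\ord_v(\fn)\le1$, these roots of unity equal $1$, and $\chi$ is unramified above $v$.

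If $v|\fn_2$, the function $\chi+\chi^{-1}$ on $I_v$ is determined by $\pi$. By the linear independence of characters, this leaves at most two choices for $\chi|_{I_v}$. When $K\neq F$ and $v$ splits, the choice at one place above $v$ determines the choice at the other, because the conjugate of $\chi$ is $\chi^{-1}$. Finally, the restrictions to all inertia groups determine $\chi$ up to a character of the class group of $K$.
\end{proof}

For $(K,\chi)\in\mathcal X(\pi)$, let $L/K$ be the cyclic extension cut out by $\chi$, of odd degree $m$. For a character $\psi:\Gal(L/K)\to\bar\F_2^\times$, set
$$u(\psi)=\dim\Hom_{\Gal(L/K)}(\Cl_L,\bar\F_2(\psi)).$$

\begin{lem}\label{class}
For $(K,\chi)\in\mathcal X(\pi)$, we have
$$\int u(\bar\chi_\iota)\,d\iota\ll\{\log(2\nr(\fn_2))\}^2.$$
\end{lem}
\begin{proof}
By Lemma~\ref{count}, $m$ is at most the ray class number of $K$ modulo $2\fn_2$, so $\log m\ll\log(2\nr(\fn_2))$. The conductor-discriminant formula gives $\log|D_L|\ll m\log(2\nr(\fn_2))$ for the discriminant $D_L$. Every ideal class of $L$ contains an integral ideal of norm at most $|D_L|^{1/2}$, whence $\#\Cl_L\le|D_L|\,\zeta(2)^{[L:\Q]}$. As $m$ is odd, we obtain
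$$\sum_\psi u(\psi)=\dim_{\F_2}\Cl_L/2\Cl_L\ll m\log(2\nr(\fn_2)).$$
When $\iota$ varies, $\bar\chi_\iota$ is uniformly distributed over the $\varphi(m)$ faithful characters of $\Gal(L/K)$. The lemma follows from $m/\varphi(m)\ll\log(2m)$.
\end{proof}

\begin{lem}\label{excbound}
Suppose that $\br_{\pi,\iota}$ is exceptional, and let $(K,\psi)$ be as in Lemma~\ref{exc}. Then
$$h^1(G_S,\br_{\pi,\iota})\le u(\psi)+u(\psi^{-1})+O(\#S).$$
\end{lem}
\begin{proof}
Let $G_{K,S}\subset G_S$ be the subgroup fixing $K$. The left-hand side is at most $h^1(G_{K,S},\psi)+h^1(G_{K,S},\psi^{-1})$; for $K\ne F$ this is Shapiro's lemma. In $H^1(G_{K,S},\psi)$, the classes which are trivial at all places above $S$ have codimension $O(\#S)$. Since $[L:K]$ is odd, restriction to $L$ embeds them in the space of everywhere unramified equivariant homomorphisms $\Gal(\bar F/L)\to\bar\F_2(\psi)$. This space has dimension $u(\psi)$. The same applies to $\psi^{-1}$.
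\end{proof}

\subsection{The proof of Theorem~\ref{T1}}
We use Theorem~\ref{T2} and Lemma~\ref{mult} when $\br_{\pi,\iota}$ is generic, and Lemma~\ref{excbound} when it is exceptional. In both cases,
$$
h^1(G_S,\br_{\pi,\iota})\le\log_2\nr(\fn)+O(\omega(\fn)+1)+\sum_{(K,\chi)\in\mathcal X(\pi)}2\,u(\bar\chi_\iota).
$$
Integrating over $\iota$ and applying Lemmas~\ref{count} and \ref{class}, we get (1).

Now let $\fn_2=\fo$. The generic terms of the sum in (2) are bounded as required by Theorem~\ref{T2} and Lemma~\ref{mult}. For the exceptional terms, the conductor of $\psi$ divides $2$, so $(K,\psi)$ belongs to a finite set depending only on $F$. There are thus $O(1)$ such terms, and each is $2^{O(\#S)}$ by Lemma~\ref{excbound}. \qed

\subsection{The proof of Theorems~\ref{T4} and \ref{T5}}
Let $A$ be modular of level $\fn$. By the N\'eron--Ogg--Shafarevich criterion, it has good reduction outside $S$. The semisimplification of $A[2]\otimes\bar\F_2$ is a sum of $\dim A$ representations $\br_{\pi,\iota}$, in which all the embeddings $\iota$ of a given $\Q(\pi)$ occur equally often. Since $h^1$ is subadditive in exact sequences, Theorem~\ref{T1} (1) gives
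$$h^1(G_S,A[2])\le\dim A\,\{\log_2\nr(\fn)+C\,X(\fn)\}.$$
Let $S'$ be the union of $S$ and the places dividing $\ff_\eta$. The twist $A^\eta$ has good reduction outside $S'$, and $A^\eta[2]\cong A[2]$. Hence
$$A^\eta(F)/2A^\eta(F)\subset\Sel_2(A^\eta/F)\subset H^1(G_{S'},A[2]).$$
Each $v\in S'-S$ increases $h^1$ by at most $\dim\Hom(I_v,A[2])=2\dim A$. This proves Theorem~\ref{T5}.

Theorem~\ref{T4} is the case $F=\Q$, $A=J_0(N)$, $\eta=1$; for (iii) we use $\dim J_0(N)\ll_\epsilon N^{1+\epsilon}$. \qed

\subsection{The proof of Corollary~\ref{C6}}
By Ribet \cite{Ribet} and Khare--Wintenberger \cite{KW}, $A$ is isogenous to the abelian variety $A_f$ of a newform $f$ of weight two. The character of $f$ is trivial because its Hecke field is totally real, and its level $N$ is square free because $A$ is semistable. We have $N_A=N^{\dim A}$ by \cite{Carayol1}, and $X(N)\ll\log N$. Now apply Theorem~\ref{T5}. \qed

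\smallskip
\noindent{\bf Remark} : If $\rank A_f(\Q)\geq r\dim A_f$, then $h^1(G_S,\br_{f,\iota})\ge r$ for every $\iota$, since the Kummer map commutes with the action of the Hecke field. For prime $N$, Theorem~\ref{T1} (2) therefore shows that such newforms give rise to only $O(N2^{-r})$ systems of Hecke eigenvalues modulo $2$. The factor $\log N$ in Theorem~\ref{T4} remains because we cannot exclude that a few of these systems account for most of the newforms.

\section{Appendix: an estimation of a certain length}

\subsection{}
Let $M$ be a module over a commutative ring. Elements $t_1,\dots,t_s$ of the ring are called \emph{independent on $M$} if $\sum_it_im_i=0$ with $m_i\in M$ implies that all the $m_i$ lie in $(t_1,\dots,t_s)M$. This notion and the next lemma go back to Lech \cite{Lech}. Independent elements also underlie Brochard's freeness criterion \cite{Brochard}. We include the short proof.

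\begin{lem}\label{lech}
Let $t_1,\dots,t_s$ be independent on $M$, let $t_1=bx$, and write $t'=(t_2,\dots,t_s)$. Then both $(b,t')$ and $(x,t')$ are independent on $M$, and the sequence
$$0\to M/(b,t')M\xrightarrow{\ x\ }M/(t_1,t')M\to M/(x,t')M\to0$$
is exact.
\end{lem}
\begin{proof}
For the exactness, only the injectivity needs an argument. Suppose $xm=\sum_it_im_i$. Multiplying by $b$, we get $t_1(m-bm_1)-\sum_{i\ge2}t_ibm_i=0$. Hence $m-bm_1\in(t_1,t')M$, and $m\in(b,t')M$.

Next suppose $bm_1+\sum_{i\ge2}t_im_i=0$. Multiplying by $x$, we see that $m_1$ and the $xm_i$ $(i\ge2)$ lie in $(t_1,t')M$. By the injectivity just proved, all the $m_i$ lie in $(b,t')M$. So $(b,t')$ is independent, and by symmetry so is $(x,t')$.
\end{proof}

\subsection{}
Let $\F$ be a finite field, and let $\Lambda=\F[[Y_1,\dots,Y_s,Z_1,\dots,Z_\kappa]]$ and $\Lambda_{\ge k}$ be as in \S4. The maximal ideal $\fM$ of $\Lambda$ satisfies $\Lambda_{\ge2k}\subset\fM^k\subset\Lambda_{\ge k}$.

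\begin{prop}\label{length}
Let $H\geq1$ be an integer. Suppose that for every $n\geq1$ there are a $\Lambda$-module $M_n$ of finite length and elements $b_{n,1},\dots,b_{n,s}\in\Lambda_{\ge4}$ such that
\begin{align*}
\dim M_n/(b_{n,1},\dots,b_{n,s})M_n&\le H,\\
\dim M_n/(b_{n,1}^a,\dots,b_{n,s}^a)M_n&\ge a^s\qquad(a=1,2,4,\dots,2^{n-1}).
\end{align*}
Then $H\ge4^s\,2^{-\kappa}$.
\end{prop}
\begin{proof}
We may assume $s\ge1$. By the first hypothesis, we can write $M_n=\Lambda^H/N_n$, and $\fM^HM_n\subset(b_{n,1},\dots,b_{n,s})M_n$. It follows that $\fM^{Hsa}M_n\subset(b_{n,1}^a,\dots,b_{n,s}^a)M_n$. By the second hypothesis,
\begin{equation}\label{growth}
\dim M_n/\fM^{Hsa}M_n\ge a^s\qquad(a=1,2,4,\dots,2^{n-1}).
\end{equation}

Each ring $\Lambda/\fM^k$ is finite. After passing to a diagonal subsequence, we may assume that, for every $k$, the submodules $N_n+\fM^k\Lambda^H$ and the classes $b_{n,i}\bmod\fM^k$ are eventually constant. In the limit we obtain $b_1,\dots,b_s\in\Lambda_{\ge4}$ and a quotient $M_\infty$ of $\Lambda^H$ such that, for every $k$,
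$$M_\infty/\fM^kM_\infty\cong M_n/\fM^kM_n\qquad\text{for all large $n$}.$$
Let $\mathfrak b=(b_1,\dots,b_s)$. Then $\dim M_\infty/(\mathfrak b+\fM^k)M_\infty\le H$ for all $k$, so $\dim M_\infty/\mathfrak bM_\infty\le H$. We have $\mathfrak b^k\subset\Lambda_{\ge4k}$, and there are $\binom{k+s-1}{s}$ monomials of degree less than $k$ in the $b_i$. Hence
\begin{equation}\label{A1}
\dim M_\infty/\Lambda_{\ge4k}M_\infty\le\dim M_\infty/\mathfrak b^kM_\infty\le H\binom{k+s-1}{s}.
\end{equation}

For a lower bound, consider
$$\mathrm{gr}\,M_\infty=\bigoplus_{k\geq0}\Lambda_{\ge k}M_\infty/\Lambda_{\ge k+1}M_\infty.$$
It is a graded module over the weighted polynomial ring $P=\F[Y_1,\dots,Y_s,Z_1,\dots,Z_\kappa]$, generated by finitely many elements of degree zero. By \eqref{growth}, $\dim M_\infty/\Lambda_{\ge2Hsa}M_\infty\ge a^s$ for every power $a$ of $2$. So $\mathrm{gr}\,M_\infty$ has Krull dimension at least $s$. One of the generators then spans a submodule $P/I$ of Krull dimension at least $s$, and some $s$ of the variables are algebraically independent modulo $I$. At most $\kappa$ of these have weight $2$. The number of monomials of weight less than $4k$ in these variables is at least the volume of the corresponding simplex. Therefore
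\begin{equation}\label{A2}
\dim M_\infty/\Lambda_{\ge4k}M_\infty\ge\frac{(4k)^s}{2^\kappa\,s!}.
\end{equation}
Comparing \eqref{A1} with \eqref{A2} and letting $k\to\infty$, we obtain the assertion.
\end{proof}

\end{document}
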